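# Measure and von Neumann rigidity for mapping class groups of infinite graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a locally finite infinite graph whose ends are all accumulated by loops. We show that $\Gamma$ can be recovered, up to proper homotopy equivalence, from the measure equivalence class of its compactly supported mapping class group, and also from the von Neumann algebra of that group. More precisely, every von Neumann coupling between two such groups factors through the space of proper homotopy equivalences. The same holds for asymptotically rigid mapping class groups.

## 1. Introduction

Throughout, $\Gamma$ and $\Gamma'$ are connected, locally finite, infinite graphs **in which every end is accumulated by loops**. Such a graph is determined up to proper homotopy equivalence by its end space [ADMQ], which can be any nonempty closed subset of the Cantor set.

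Write $\operatorname{Map}(\Gamma)$ for the mapping class group of Algom-Kfir–Bestvina [AB], and $\operatorname{Map}_c(\Gamma)$ for its countable normal subgroup of compactly supported classes. A countable group $\Lambda$ is **admissible** for $\Gamma$ if $\operatorname{Map}_c(\Gamma)\le\Lambda\le\operatorname{Map}(\Gamma)$ and $\Lambda/\operatorname{Map}_c(\Gamma)$ has the Haagerup property.

**Theorem 1.1.** *Let $\Lambda,\Lambda'$ be admissible for $\Gamma,\Gamma'$. If $\Lambda$ and $\Lambda'$ are measure equivalent, or have isomorphic group von Neumann algebras, then $\Gamma$ and $\Gamma'$ are proper homotopy equivalent. In particular, the following are equivalent:*

1. *$\Gamma$ and $\Gamma'$ have homeomorphic end spaces;*
2. *$\operatorname{Map}_c(\Gamma)$ and $\operatorname{Map}_c(\Gamma')$ are measure equivalent;*
3. *$L(\operatorname{Map}_c(\Gamma))\cong L(\operatorname{Map}_c(\Gamma'))$.*

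We treat both hypotheses at once. Following Ishan–Peterson–Ruth [IPR], a **von Neumann coupling** of $\Lambda$ and $\Lambda'$ is a nonzero von Neumann algebra $\mathcal M$ with a faithful normal semifinite trace $\operatorname{Tr}$ and commuting trace-preserving actions of the two groups. Each action must have a fundamental domain of finite trace, that is, a finite-trace projection whose translates sum to $1$. A measure equivalence coupling $\Omega$ gives the coupling $L^\infty(\Omega)$, and an isomorphism $L(\Lambda)\cong L(\Lambda')$ gives the coupling $B(\ell^2\Lambda')$.

Let $\operatorname{Iso}(\Gamma,\Gamma')$ be the set of proper homotopy equivalences $\Gamma\to\Gamma'$ up to proper homotopy. Hill–Kopreski–Rechkin–Shaji–Udall [HKRSU, Theorem 1.1] identify it with the Polish space of isomorphisms between the two sphere complexes. Theorem 1.1 follows from a description of all couplings.

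**Theorem 1.2.** *Let $\mathcal M$ be a von Neumann coupling of admissible groups $\Lambda,\Lambda'$. There is a projection-valued measure $\Pi$ on $\operatorname{Iso}(\Gamma,\Gamma')$, with values in $\mathcal M$ and total mass $1$, such that*
$$(g,g')\cdot\Pi(B)=\Pi(g'Bg^{-1}).$$
*In particular, every measure equivalence coupling admits an equivariant measurable map to $\operatorname{Iso}(\Gamma,\Gamma')$.*

The asymptotically rigid groups that Hill–Kwak–Udall–West [HKUW] attach to such graphs are admissible. Their quotients are virtually abelian groups or Higman–Thompson groups, and the latter have the Haagerup property [Hu]. They include the graph Houghton groups, which are finitely presented once there are three ends.

**Corollary 1.3.** *Graph Houghton groups of infinite-rank graphs with different numbers of ends are not measure equivalent, and their von Neumann algebras are not isomorphic.*

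The proof first uses property (T) to show that a coupling carries each subgroup supported in a compact set into another such subgroup. Comparing commensurators turns this into a matching between the finite intersections of mapping class groups of compact submanifolds. We then recognize submanifolds and spheres in these posets. The result is a matrix of projections indexed by pairs of spheres. Finally, we show that its entries commute and that almost every point of their joint spectrum comes from a diffeomorphism.

### 1.1. Motivation

Ivanov's theorem on the curve complex underlies a sequence of stronger rigidity theorems. Kida [K] used it to show that self-couplings of finite-type mapping class groups factor through the group, in the manner of Furman's theorem for lattices [F]. Guirardel–Horbez [GH] proved measure equivalence rigidity for $\operatorname{Out}(F_n)$, and the recent preprint [W] treats the von Neumann algebras of mapping class groups of closed surfaces.

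In infinite type, Bavard–Dowdall–Rafi [BDR] deduced algebraic rigidity for surfaces from an Ivanov theorem. The paper [HKRSU] supplies the Ivanov theorem for graphs and asks when the group determines the graph. We study that question for relations much coarser than isomorphism. We know of no earlier measure equivalence or von Neumann algebra rigidity theorem for big mapping class groups, of graphs or of surfaces.

Several ingredients have precedents. Section 3.1 parallels the study of stabilizers of families of free splittings in [GH]. Section 4.1 is a version of Popa's intertwining [P] for couplings. Property (T) is used to locate subalgebras of infinite direct sums by Chifan–Udrea [CU]. Matrices of projections whose rows and columns sum to $1$ are Wang's quantum permutations [Wa]. The last step, which spreads information from one sphere system by elementary moves, follows the plan of [HKRSU, §3].

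### 1.2. Outline of the paper

Section 2 collects facts about spheres and free groups. Section 3 studies the poset of closed subgroups and is purely topological. Section 4 shows that a coupling matches these posets. Section 5 proves Theorem 1.2, and Section 6 records the cases left open.

## 2. Preliminaries

We write $H\le_v H_1$ if $H\cap H_1$ has finite index in $H$, and $H\sim H_1$ if the two groups are commensurable. The commensurator $\operatorname{Comm}(H)$ is taken in the admissible group at hand. An object is **$H$-periodic** if a finite-index subgroup of $H$ fixes it.

### 2.1. Spheres and domains

We may assume that $\Gamma$ is a tree with loops attached. Let $M\supset\Gamma$ be the double of a three-dimensional thickening of $\Gamma$. By [U, Theorem 1.1], $\operatorname{Map}(\Gamma)$ is the mapping class group of $M$ modulo sphere twists, and it acts faithfully on the set of spheres. Spheres are essential and are taken up to isotopy.

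For a submanifold $V$, let $G_V\le\operatorname{Map}(\Gamma)$ consist of the classes with compact support in $V$. Thus $\operatorname{Map}_c(\Gamma)=G_M$.

A **sided sphere** $b$ is a cooriented sphere, and $\bar b$ is its opposite. We say that $b$ **faces** the region into which it points. Boundary spheres of a submanifold are sided so as to face it. We use the following standard facts [L, H, HV]; see also [HKRSU, §2.1].

- **(S1)** A lift of a sphere to the universal cover $\widetilde M$ divides $\operatorname{Ends}(\widetilde M)$ into two nonempty clopen sets, its **half-spaces**. A half-space determines the lift up to isotopy, and no nontrivial deck transformation preserves it. Finitely many pairwise disjoint spheres can be realized disjointly, uniquely up to isotopy. Tubing two spheres together produces a Boolean combination of their half-spaces.
- **(S2)** If $g\in G_V$ fixes each sphere of a finite system $\Sigma\subset V$, with its sides, then $g$ is a product of elements supported in the components of $V\setminus\Sigma$.
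- **(S3)** Let $K$ be compact, connected and bounded by $s\ge1$ spheres, with $\pi_1K$ of **rank** $n$. The homotopy classes of paths in $K$ with ends on $\partial K$, called **arcs**, form a groupoid whose objects are the boundary spheres. The group $G_K\cong F_n^{s-1}\rtimes\operatorname{Aut}(F_n)$ is the group of automorphisms of this groupoid that fix the objects.

In (S3), nothing further dies on passing from $K$ to $M$. Indeed, if a diffeomorphism is trivial in $\operatorname{Map}(\Gamma)$, then by (S1) a lift fixing one half-space fixes all of them, so it fixes every arc.

Let $t_{b,w}$ be the slide of a sided sphere $b$ around a loop $w$. If $b\subset\partial K$ and $w\in\pi_1(K,b)$, it prepends $w$ to arcs starting at $b$ and appends $w^{-1}$ to arcs ending there. For $g\in G_K$ we have $gt_{b,w}g^{-1}=t_{b,g(w)}$, so these slides form a normal subgroup $T_{b,K}$. When $n\ge2$, the kernel of $G_K\to\operatorname{Out}(F_n)$ is $\prod_bT_{b,K}\cong F_n^s$.

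**Definition 2.1.** A **domain** is a compact submanifold bounded by spheres, possibly empty or disconnected, with no simply connected component and no compact complementary component. Let $\mathcal K$ be the set of connected domains of rank at least $2$.

For a domain $K$, every component of $K^c=M\setminus K$ has infinite rank. The group $G_K$ is the product of the groups of the components of $K$, and $G_K\cap G_{K^c}=1$. A sphere is **outside** $K$ if it can be isotoped into $K^c$. This includes the spheres of $\partial K$.

### 2.2. Periodic spheres

**Lemma 2.2.** *Let $K$ be a domain and let $\widetilde H$ be a group of lifts of elements of $G_K$. Every $\widetilde H$-periodic half-space $X$ is a Boolean combination of $\widetilde H$-periodic half-spaces whose spheres miss $\partial K$.*

*Proof.* Put the sphere $S$ of $X$ in Hatcher normal form [H] with respect to a pants decomposition containing $\partial K$. Its lift meets each lift of a sphere of $\partial K$ in at most one circle, and meets it exactly when their partitions cross. We induct on the number of crossings.

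Surger $S$ along an innermost disk in $\partial K$. After possibly replacing $X$ by its complement, the two resulting spheres have half-spaces $X\cap Y$ and $X\setminus Y$, where $Y$ belongs to a crossing lift. Both have fewer crossings. The stabilizer of $X$ permutes the finitely many crossing lifts, so $Y$ and both new half-spaces are periodic. ∎

**Lemma 2.3.** *Let $K\in\mathcal K$.*

*(a) Suppose $R\le G_K$ has no periodic arc between distinct boundary spheres, and contains a nontrivial subgroup $R_0\le T_{b,K}$ normalized by a finite-index subgroup of $T_{b,K}$. Then every $R$-periodic sphere in $K$ is parallel to $\partial K$.*

*(b) A sphere is $G_K$-periodic if and only if it is outside $K$.*

*(c) If $L$ is a domain and $G_K\le_vG_L$, then $K\subset L$. Hence, if all components of a domain $J$ lie in $\mathcal K$, then $\operatorname{Comm}(G_J)$ is the stabilizer of $J$.*

*Proof.* (a) Suppose $c\subset K$ is periodic and not boundary parallel, and let $V$ be the piece of $K\setminus c$ at $b$. By (S2), a finite-index subgroup of $R_0\le\pi_1(K,b)$ normalizes the free factor $\pi_1(V,b)$. Proper free factors are malnormal and of infinite index, so this factor is trivial or everything. As the rank is at least $2$, the sphere $c$ cuts off a simply connected piece. That piece contains two spheres of $\partial K$, and the arc between them is periodic, a contradiction.

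(b) Spheres outside $K$ are fixed. Conversely, let $X$ be a half-space of a periodic sphere, and lift a finite-index subgroup of $G_K$ so that it fixes $X$. By (a), the spheres supplied by Lemma 2.2 are outside $K$. Their lifts lie in a single lifted component of $K^c$, because $G_K$ has no nontrivial periodic arc. So no lift of $\partial K$ crosses $X$. The sphere therefore misses $\partial K$, and (a) applies.

(c) By (b), $\partial L$ is outside $K$, so $K$ lies in $L$ or in $L^c$. The second case is excluded by $G_L\cap G_{L^c}=1$. ∎

A **tether** is an end $\xi$ of $\widetilde M$ given by a lift of a ray in the maximal tree of $\Gamma$. Each $g\in\operatorname{Map}_c(\Gamma)$ has a unique lift $g_\xi$ fixing $\xi$, namely the one that is the identity on a tail of the ray.

A **tethered sphere** is a pair $(\xi,X)$ of a tether and a half-space, taken up to deck transformations. The group $\operatorname{Map}_c(\Gamma)$ permutes these pairs, and $g$ fixes $(\xi,X)$ exactly when $g_\xi X=X$. The pair is **outside** a domain $K$ if its lifted sphere and a tail of its ray lie in the same lift $\widetilde W$ of a component $W$ of $K^c$. Such pairs are fixed by $G_K$, and the converse holds in the following form.

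**Lemma 2.4.** *Suppose $g\in\operatorname{Map}_c(\Gamma)$ fixes every tethered sphere outside $K$ whose sphere is nonseparating in its component $W$. Then $g\in G_K$.*

*Proof.* Fix $\widetilde W$. The lifts $g_\xi$ for tethers in $\widetilde W$ fix a common half-space, so they coincide. This lift fixes every lifted sphere in $\widetilde W$, including the boundary spheres. Indeed, tubing a sphere to a distant nonseparating sphere makes it nonseparating, so its half-spaces are Boolean combinations of fixed ones.

Choose a domain $L\supset K$ with $g\in G_L$. By (S2), $g=g_1g_2$ with $g_1\in G_K$ and $g_2\in G_{L\setminus K}$. By the first paragraph, $g_2$ fixes every arc of every component of $L\setminus K$. So $g_2=1$ by (S3). ∎

### 2.3. Free groups

We quote three results.

- **(F1)** Ascending chains of subgroups of bounded rank in a free group stabilize [T], and the subgroup fixed by any set of automorphisms of $F_n$ has rank at most $n$ [DV]. Hence, for $A\le\operatorname{Aut}(F_n)$, the $A$-periodic elements form a subgroup of rank at most $n$. It is closed under roots and is fixed pointwise by a finite-index subgroup of $A$.
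- **(F2)** Let $P_1,\dots,P_s\le F_n$ be finitely generated, and suppose $F_n$ has no free splitting in which they are all elliptic. Let $O\le\operatorname{Out}(F_n)$ consist of the classes acting on each $P_i$ by a conjugation. The canonical JSJ tree is a minimal $O$-invariant $F_n$-tree, possibly a point, with infinite cyclic edge groups and with every $P_i$ elliptic. A vertex fixed by a nonabelian $P_i$ is rigid, and a finite-index subgroup of $O$ acts on its stabilizer by conjugations [GL, §3 and Proposition 4.7].
- **(F3)** $\operatorname{Aut}(F_n)$ has property (T) for $n\ge6$ [KKN].

## 3. Closed subgroups

A subgroup of $\operatorname{Map}_c(\Gamma)$ is **bounded** if it lies in $G_K$ for some domain $K$. It is **closed** if it is commensurable with a finite intersection of such groups $G_K$. Let $\mathcal F$ be the countable set of closed subgroups up to commensurability, ordered by $\le_v$.

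### 3.1. Supports

**Lemma 3.1.** *For a domain $K$, the subgroup of $G_K$ fixing finitely many given arcs is a finite intersection of groups $G_L$, with $L$ a domain.*

*Proof.* The stabilizer of an arc between distinct boundary spheres is $G_L$, where $L$ is obtained by tubing the two spheres together along the arc.

For a loop $w$ at $b$, choose a nonseparating sphere $z$ in the adjacent component of $K^c$. Transport $w$ to $z$ and put $u=t_{z,w}$. If $g\in G_K$ fixes $w$, then $g$ commutes with $u$, so $g\in G_{uK}$. For the converse, take a loop $y$ outside $K$ that crosses $z$ once and satisfies $u(y)=wy$. If $g\in G_K\cap G_{uK}$, then $g$ fixes both $y$ and $wy$, so it fixes $w$. ∎

The **complexity** of a domain is the sum of $2n+s-2$ over its components. This is the number of pairs of pants in a decomposition. A **support** of a bounded group $H$ is a domain $K$ with $H\le_vG_K$ that contains no domain of smaller complexity with this property. Every domain $L$ with $H\le_vG_L$ contains a support.

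Given a support $K$ and a sphere $b\subset\partial K$, let $P_b\le\pi_1(K,b)$ be the group of $H$-periodic loops. Let $G_K(P)$ be the subgroup of $G_K$ fixing every $P_b$ pointwise.

**Proposition 3.2.** *We have $H\le_vG_K(P)$, and $G_K(P)$ fixes every $H$-periodic tethered sphere. Moreover, $G_K(P)$ equals*
$$\overline H:=\bigcap\{G_L:\ L\text{ a domain},\ H\le_vG_L\}.$$

*Proof.* The first claim follows from (F1), so assume $H\le G_K(P)$. Let $(\xi,X)$ be periodic, and let $H$ act by the lifts $h_\xi$. By Lemma 2.2, we may assume that the lifted sphere $\widetilde S$ of $X$ misses the lifts of $\partial K$. In the tree dual to those lifts, follow the path from the region containing $\xi$ to $\widetilde S$. All edges of this path are periodic.

Suppose the path has reached a lifted component of $K^c$ on which every $g_\xi$, for $g\in G_K(P)$, is the identity. This holds at the start. If $\widetilde S$ lies in that region or its boundary, we are done. Otherwise the path enters a lift of $K$ through some $\tilde b$. It next meets a periodic lifted sphere $\tilde c$, which is either the next edge or $\widetilde S$.

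If $\tilde c$ projects to $b$, then $\tilde c=w\tilde b$ with $w\in P_b$. Each $g_\xi$ then fixes $\tilde c$ and is the identity on the next region, so we continue.

Suppose instead that $\tilde c$ projects to a sphere $c\ne b$. Replace $\tilde c$ by the first lift of $c$ on the way from $\tilde b$, which is also periodic. Tubing $b$ to $c$ along the resulting arc gives a periodic sphere $d$, and $b,c,d$ bound a pair of pants. Remove this pair of pants from $K$ and discard any simply connected components. This leaves a domain $K_1$ of smaller complexity, and $H\le_vG_{K_1}$ by (S2). This contradicts the choice of $K$ and proves the second claim.

If $H\le_vG_L$, then the tethered spheres outside $L$ are $H$-periodic, so $G_K(P)\le G_L$ by Lemma 2.4. Thus $G_K(P)\le\overline H$. Lemma 3.1 gives the reverse inclusion. ∎

So $\overline H$ is closed and is normalized by $\operatorname{Comm}(H)$. A bounded group $H$ is closed exactly when $H\sim\overline H$.

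**Corollary 3.3.** *Descending chains in $\mathcal F$ stabilize.*

*Proof.* Choose nested supports. Their complexities stabilize, so eventually one domain supports all terms. From then on the groups $P_b$ increase, and they stabilize by (F1). ∎

### 3.2. Commensurated subgroups

**Lemma 3.4.** *Let $K$ be a domain and $H$ a bounded group. If $G_{K^c}\le_v\operatorname{Comm}(H)$, then $H\le_vG_K$.*

*Proof.* Put $U=G_{K^c}\cap\operatorname{Comm}(H)$, and let $(\xi,X)$ be outside $K$, with sphere $S$ nonseparating in its component $W$. By Lemma 2.4 and Proposition 3.2, it suffices to show that $(\xi,X)$ is $H$-periodic.

Let $L$ be the domain corresponding to a large ball in $\Gamma$. We can arrange that:

- $K\subset L$ and $H\le G_L$;
- $V=L\cap W$ is connected and $S$ is nonseparating in it;
- the ray of $\xi$ makes its final exit from the lift of $V$ containing the lifted sphere.

Tube together the boundary spheres of $V$ along arcs missing $S$. This gives a domain $B_0\subset V$ with one boundary sphere, such that $S\subset B_0$ and $\pi_1B_0=\pi_1V$.

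The component of $L^c$ containing the tail of the ray has infinite rank. So it contains disjoint copies $B_1,B_2,\dots$ of $B_0$, which we join to the tail by arcs. The finitary permutations of the $B_i$ along these arcs form a subgroup of $G_{K^c}$. The infinite alternating group has no proper subgroup of finite index, so some $u\in U$ in this subgroup carries $B_0$ to $B_1$. Then $u(\xi,X)$ is outside $L$, hence periodic. Since $u$ commensurates $H$, the pair $(\xi,X)$ is periodic too. ∎

**Lemma 3.5.** *Let $K\in\mathcal K$.*

*(a) Consider the infinite closed subgroups $H$ with $H\le_vG_K\le_v\operatorname{Comm}(H)$. If $\partial K$ is connected, the only one is $G_K$. Otherwise the minimal ones are the groups $T_{b,K}$.*

*(b) If $K\subset L\in\mathcal K$ and $T_{b,K}\le_vT_{c,L}$, then $b=c$ as sided spheres.*

*Proof.* (a) Take $1\ne g\in\overline H\le G_K$. It acts nontrivially on some $\pi_1(K,b)$, hence on every finite-index subgroup of that group. Taking commutators shows that $R=\overline H\cap T_{b,K}$ is nontrivial. It is normalized by a finite-index subgroup of $T_{b,K}$, so it has no nontrivial periodic arc starting at $b$.

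Obtain $J$ from $K$ by tubing together all boundary spheres other than $b$. By Lemma 2.3(a), $J$ is a support of $R$. Proposition 3.2 then gives $\overline R=G_K$ if $\partial K$ is connected, and $\overline R=T_{b,K}$ otherwise. Now $\overline R\le_vH$. In the second case the groups $T_{b,K}$ are closed by Lemma 3.1 and intersect pairwise trivially, so the claim follows.

(b) Elements of $T_{c,L}$ act on $\pi_1L$ by inner automorphisms. Suppose the component of $L\setminus K$ behind $b$ contains a loop, or meets $K$ along a second sphere. For $w\ne1$, the slide $t_{b,w}$ is then represented by a nontrivial automorphism fixing the nonabelian group $\pi_1K$, so it is not inner. Hence that component is simply connected, and its other boundary spheres $c_1,\dots,c_k$ lie in $\partial L$. Now $t_{b,w}=\prod_it_{c_i,w}$, which forces $k=1$ and $b=c$. ∎

### 3.3. Recognizing submanifolds

Not every closed subgroup has the form $G_K$. For instance, the mapping class group of a surface with one boundary component is closed. The following configuration detects the difference.

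**Definition 3.6.** A **fork** over $H\in\mathcal F$ is a triple $E,Z,D\in\mathcal F$ such that:

1. $H,Z,D\le_vE\le_v\operatorname{Comm}(H)\cap\operatorname{Comm}(Z)$;
2. no element of $\mathcal F$ lies strictly between $H$ and $E$;
3. $Z\not\le_vH$, $D\not\le_vH$, and $Z\cap D$ is finite.

**Proposition 3.7.** *There is no fork over $G_K$ for $K\in\mathcal K$.*

*Proof.* Suppose $(E,Z,D)$ is a fork, and write $\overline E=G_J(P)$ for a support $J$. By Lemma 2.3(c), $K$ lies in a component $J_0$ of $J$, and $\overline E$ contains $G_K$ and virtually preserves $K$. The loops in the groups $P_b$ are fixed by $G_K$. As $G_K$ fixes no nontrivial arc of $K$, these loops can be homotoped off $K$.

Suppose $J_0$ has larger rank than $K$, and take a nonseparating sphere $z\subset K$. Write
$$\pi_1(K\setminus z)=A,\qquad \pi_1K=A*\langle x\rangle,\qquad \pi_1(J_0\setminus z)=A*B.$$
For $1\neq y\in B$, the slide $t_{z,y}$ lies in $G_J(P)$. Its $k$-th power sends $x$ to $y^kx$, which is not conjugate into $\pi_1K$ when $k\ne0$. So no nontrivial power preserves $K$, a contradiction.

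The ranks therefore agree, and the components of $J_0\setminus K$ are simply connected. By (S2) we may replace $J_0$ by $K$, so that $J=K\sqcup L$.

Choose a support of $Z$ inside $J$. Proposition 3.2 gives $\overline Z=Z_K\times Z_L$, with $Z_K\le G_K$ and with $Z_L\le G_L$ infinite. The group $G_K\times Z_L$ is closed by Lemma 3.1, so it is commensurable with $E$ by condition 2. In the same way $G_K\times D_L\sim E$. Hence $Z_L\sim D_L$, which contradicts condition 3. ∎

For the converse we need an element that imitates a slide along a fixed loop.

**Lemma 3.8.** *Let $H=G_K(P)$ be infinite, with $K$ a connected support, and suppose some $P_b$ is nontrivial. Then there are a sphere $b\subset\partial K$, a loop $w\in P_b$, an arc $\alpha$ and an element $g\in H$ such that $g(\alpha)=t_{b,w}(\alpha)$ and no nontrivial power of $t_{b,w}$ fixes $\alpha$.*

*Proof.* If some $P_b=\langle w\rangle$ is infinite cyclic, take $g=t_{b,w}$. For $\alpha$ take an arc from $b$ to another boundary sphere, or a loop not commuting with $w$. One of these exists because $G_K$ is infinite.

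If $P_b\ne1$ and $P_c=1$, take any $1\ne w\in P_b$, any arc $\alpha$ from $b$ to $c$, and the element $g\in T_{c,K}$ sending $\alpha$ to $w\alpha$.

It remains to treat the case where every $P_c$ is nonabelian. Transport these groups to $F=\pi_1(K,b)$. Then $H$ is identified with the group of automorphisms of $F$ that fix $P_b$ pointwise and act on each $P_c$ by a conjugation, and it embeds in $\operatorname{Out}(F)$. We claim that $F$ has a one-edge splitting with all $P_c$ elliptic, with $P_b$ in a vertex group $A$, and with edge group either trivial or generated by some $w\in P_b$.

If there is no such free splitting, apply (F2). The JSJ tree is not a point, since $H$ is infinite. Let $v$ be the vertex fixed by $P_b$. A finite-index subgroup of $H$ acts on the stabilizer $F_v$ by conjugations that centralize $P_b$, hence trivially. So $F_v=P_b$. Collapsing all edge orbits except that of one edge at $v$ proves the claim.

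If the edge group is trivial, choose any $1\ne w\in P_b$. There are two cases.

- For an amalgam of $A$ and $B$, let $g$ be the identity on $A$ and conjugation by $w$ on $B$. The centralizer of $w$ lies in $P_b\le A$, because $P_b$ is closed under roots. So some $\alpha\in B$ does not commute with $w$.
- For an HNN extension with stable letter $x$, let $g$ be the identity on $A$ and send $x$ to $wx$. Choose $\alpha\in xAx^{-1}$ not commuting with $w$.

In both cases $g\in H$ and $g(\alpha)=w\alpha w^{-1}$. ∎

**Proposition 3.9.** *If there is no fork over $H\in\mathcal F$, then $H\sim G_K$ for a domain $K$ whose components all lie in $\mathcal K$.*

*Proof.* We may take $H=G_K(P)$ with $K$ a support. By minimality, the factor of $H$ on each component is infinite. Suppose some $P_b$ is nontrivial, and apply Lemma 3.8 to its component.

Choose a nonseparating sphere $z$ in the component of $K^c$ adjacent to $b$. Enlarge $K$ to a domain $K^+$ by adding a pair of pants with boundary $b,z,b^+$. Then $G_{K^+}=T_{z,K^+}\rtimes G_K$. Let $E\le G_{K^+}$ be the subgroup fixing $P_c$ for $c\ne b$, the copy of $P_b$ at $b^+$, and the copy of $w$ at $z$. Then
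$$E=H\times Z,\qquad Z=\{t_{z,v}:vw=wv\}\cong\mathbb Z.$$
Here $Z$ is the subgroup of $E$ fixing all arcs with no end on $z$.

Obtain $\alpha_z$ from $\alpha$ by moving each of its ends on $b$ to $z$, and let $D$ be its stabilizer in $E$. By Lemma 3.1, the groups $E,Z,D$ are closed. By Lemma 3.8, $D$ contains $g^{-1}t_{z,w}$ and meets $Z$ trivially. So $(E,Z,D)$ is a fork, a contradiction.

Thus all $P_b$ are trivial. This also excludes components of rank one, in which every loop is periodic. ∎

## 4. Von Neumann couplings

From now on $\mathcal M$ is a coupling of admissible groups $\Lambda,\Lambda'$. Primed symbols refer to $\Gamma'$. Every statement has a mirror version with the two sides exchanged.

### 4.1. Intertwining projections

Let $q$ be a finite-trace fundamental domain for $\Lambda'$. Summing its translates over a transversal gives a fundamental domain $\rho$ for any $H'\le\Lambda'$. If $\rho_1$ is another one and $x\in\mathcal M^{H'}$, then
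$$\|x\rho\|_2^2=\sum_{k\in H'}\|(k\rho_1)x\rho\|_2^2=\sum_{k\in H'}\|\rho_1x(k^{-1}\rho)\|_2^2=\|\rho_1x\|_2^2.$$
So $\tau_{H'}(x)=\operatorname{Tr}(\rho x\rho)$ is a faithful normal semifinite trace on $\mathcal M^{H'}$. It does not depend on $\rho$, and is therefore $\Lambda$-invariant. The trace $\tau_{\Lambda'}$ is finite. For $H'\le H_1'$ and positive $a\in\mathcal M^{H'}$, the definition gives
$$\tau_{H'_1}\Big(\sum_{t\in H_1'/H'}ta\Big)=\tau_{H'}(a).\tag{1}$$

**Definition 4.1.** For $H\le\Lambda$ and $H'\le\Lambda'$, let $C(H,H')$ be the set of positive $a\in\mathcal M^{H\times H'}$ for which $\sum_{t\in\Lambda'/H'}ta$ is bounded. Let $[H\prec H']$ be the join of the support projections of these elements.

**Lemma 4.2.**

*(a) The projection $[H\prec H']$ decreases with $H$ and increases with $H'$. It is equivariant and depends only on the two commensurability classes.*

*(b) It is the join of the $H\times H'$-invariant projections of finite $\tau_{H'}$-trace. Hence it dominates the left and right supports of every $H$-invariant vector in $L^2(\mathcal M^{H'},\tau_{H'})$.*

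*(c) Every element of $C(H,H_1')$ commutes with $[H\prec H_2']$, and*
$$[H\prec H_1']\,[H\prec H_2']=[H\prec H_1'\cap H_2'].$$

*(d) If $[H_1\prec H']\,[H'\prec H_2]\ne0$, then $H_1\le_vH_2$.*

*Proof.* (a) To enlarge $H'$, or to enlarge $H$ by finite index, sum over cosets. Shrinking $H$, or shrinking $H'$ by finite index, preserves membership in $C(H,H')$.

(b) By (1), elements of $C(H,H')$ have finite trace, so their supports are joins of such projections. Conversely, let $f$ be such a projection. By (1), the sum $\sum_{t\in\Lambda'/H'}tf$ is an integrable positive operator affiliated with $\mathcal M^{\Lambda'}$. Its spectral projections $z_n$ for $[0,n]$ are $H\times\Lambda'$-invariant and increase to $1$. Then $z_nfz_n\in C(H,H')$ and $z_nfz_n\to f$ strongly.

(c) Put $p_i=[H\prec H_i']$ and $p=[H\prec H_1'\cap H_2']\le p_i$. If $a_i\in C(H,H_i')$, then $a_1a_2a_1\in C(H,H_1'\cap H_2')$, as one sees by summing first over $H_1'/(H_1'\cap H_2')$. So $a_1$ maps the range of $p_2$ into the range of $p$. Being self-adjoint, $a_1$ commutes with $p_2$, and its support times $p_2$ is at most $p$. Now take the join over $a_1$.

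(d) Choose $a\in C(H_1,H')$ and $b\in C(H',H_2)$ with $ab\ne0$. The function
$$gH_2\mapsto\tau_{H'}\big(a^{1/2}(gb)a^{1/2}\big)$$
on $\Lambda/H_2$ is nonnegative, summable and $H_1$-invariant. It is positive at $H_2$, so the $H_1$-orbit of that coset is finite. ∎

### 4.2. Bounded subgroups

**Lemma 4.3.** *Every domain $K$ lies in a domain $L$ with the following property: positive definite functions on $G_L$ that converge pointwise to $1$ converge uniformly on $G_K$.*

*Proof.* We may assume $K$ is connected of rank $n\ge5$. Add one handle, with core $y$, to obtain $L$. Then $G_L=F_{n+1}^{s-1}\rtimes\operatorname{Aut}(F_{n+1})$. For $w\in F_n$, let $\nu_w\in\operatorname{Aut}(F_{n+1})$ fix $F_n$ and send $y$ to $yw$. We have
$$t_{b,w}=(t_{b,y}^{-1}\nu_wt_{b,y})\,\nu_w^{-1}.$$
So $G_K$ lies in a product of finitely many conjugates of $\operatorname{Aut}(F_{n+1})$, and (F3) applies. ∎

**Proposition 4.4.** *If $H\le\Lambda$ is bounded and $K_1'\subset K_2'\subset\cdots$ are domains exhausting $M'$, then $\bigvee_m[H\prec G_{K_m'}]=1$.*

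*Proof.* Put $N'=\operatorname{Map}_c(\Gamma')$ and normalize the trace so that $\operatorname{Tr}q=1$.

*Step 1: $[H\prec N']=1$ for every bounded $H$.* Choose normalized positive definite functions $\varphi_j\to1$ on $\Lambda'$ that come from $c_0(\Lambda'/N')$. The function
$$\psi_j(g)=\sum_{k\in\Lambda'}\varphi_j(k)\operatorname{Tr}\big((gq)(kq)\big)$$
is positive definite on $\Lambda$. Indeed, if $\varphi_j$ is the coefficient of a vector $v$ in a representation $\pi$, then $\psi_j$ is the coefficient of $\sum_kkq\otimes\pi(k)v$ in the induced representation of [IPR], up to complex conjugation.

Since $\psi_j\to1$ pointwise, Lemma 4.3 makes the convergence uniform on $H$. So for $\varepsilon>0$ there is a finite union $F$ of cosets of $N'$ such that $\eta=\sum_{k\in F}kq$ satisfies $\operatorname{Tr}((hq)\eta)\ge1-\varepsilon$ for all $h\in H$.

Work in $L^2(\mathcal M^{N'},\tau_{N'})$, and put $\xi=\sum_{k\in N'}kq$. By (1), $\langle h\xi,\eta\rangle\ge1-\varepsilon$. Some convex combinations $a_i$ of the vectors $h\xi$ converge to an $H$-invariant vector $a$. The projection $z=[H\prec N']$ is $H\times\Lambda'$-invariant, and $a=zaz$ by Lemma 4.2(b). Therefore
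$$1-\varepsilon\le\lim_i\langle za_iz,\eta\rangle\le\tau_{N'}(z\xi z)=\tau_{\Lambda'}(z).$$
As $\varepsilon$ is arbitrary, $z=1$.

*Step 2.* Take $H\le G_K$ and $L$ as in Lemma 4.3. By Step 1, the $G_L\times N'$-invariant projections $f$ with $\tau_{N'}(f)<\infty$ have join $1$. Fix one, and fix a fundamental domain $r$ for $N'$. Put
$$N_m'=G_{K_m'},\qquad R_m=\sum_{k\in N_m'}kr,\qquad \xi_m=R_mf.$$
Let $\rho_m\ge r$ be a fundamental domain for $N'_m$ that is a sum of translates of $r$. Left multiplication by $\rho_m$ embeds $L^2(\mathcal M^{N_m'},\tau_{N'_m})$ isometrically in $L^2(\mathcal M)$ and sends $\xi_m$ to $rf$. So $\|\xi_m\|=\|rf\|_2$, and for $h\in G_L$,
$$\langle h\xi_m,\xi_m\rangle=\langle r(hR_m)f,\,rf\rangle\longrightarrow\|rf\|_2^2.$$
The limit holds because the operators $r(hR_m)f$ are bounded in $L^2(\mathcal M)$ and converge strongly to $rf$.

By Lemma 4.3, the distance from $\xi_m$ to the $H$-invariant vectors tends to $0$. Let $z=\bigvee_m[H\prec N'_m]$, which is $N'$-invariant. Lemma 4.2(b) gives
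$$\|rf(1-z)\|_2=\|\xi_m(1-z)\|\longrightarrow0.$$
So $rf(1-z)=0$. Summing over $N'$-translates gives $f\le z$, and hence $z=1$. ∎

### 4.3. Matching closed subgroups

For $H\in\mathcal F$ and $H'\in\mathcal F'$ put
$$e(H,H')=[H\prec H']-\bigvee\big\{[H\prec Y']:Y'\in\mathcal F'\text{ strictly below }H'\big\}.$$
For fixed $H$, these projections are pairwise orthogonal by Lemma 4.2(c). Induction using Corollary 3.3 gives $[H\prec H']=\sum_{Y'\le_vH'}e(H,Y')$. So $\sum_{H'}e(H,H')=1$ by Proposition 4.4. Equivariance and orthogonality also give
$$e(H,H')\in C(\operatorname{Comm}H,\operatorname{Comm}H').\tag{2}$$
Define $e(H',H)$ by the mirror construction.

**Proposition 4.5.** *We have $e(H,H')=e(H',H)$. Thus every row and every column of $e$ sums to $1$.*

*Proof.* Let $K$ be a domain, and suppose $e(G_K,H')\,e(H',Y)\ne0$. Lemma 4.2(d) gives $G_K\le_vY$. Together with (2), it also gives $\operatorname{Comm}(G_K)\le_v\operatorname{Comm}(Y)$. So $Y\sim G_K$ by Lemma 3.4. Summing over $Y$ shows that $e(G_K,H')\le[H'\prec G_K]$.

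Now let $H=\bigcap_iG_{K_i}$. Since $e(G_{K_i},Y')\le[H\prec Y']$, this projection is orthogonal to $e(H,H')$ unless $H'\le_vY'$. In that case it lies below $[H'\prec G_{K_i}]$. Summing over $Y'$ gives $e(H,H')\le[H'\prec G_{K_i}]$ for each $i$, and so $e(H,H')\le[H'\prec H]$.

Thus $e(H,H')\,e(H',Y)\ne0$ forces $Y\le_vH$. By Lemma 4.2(d) it also forces $H\le_vY$. Hence $e(H,H')\le e(H',H)$, and symmetry gives equality. ∎

**Lemma 4.6.**

*(a) If $e(H_1,H_1')\,e(H_2,H_2')\ne0$, then*
$$H_1\le_vH_2\iff H_1'\le_vH_2',\qquad H_1\le_v\operatorname{Comm}H_2\iff H_1'\le_v\operatorname{Comm}H_2'.$$

*(b) If $H_1\le_v\operatorname{Comm}H_2$, then the rows of $H_1$ and $H_2$ commute.*

*(c) If $e(H_1,H_1')\wedge e(H_2,H_2')\ne0$ and $H_1'\cap H_2'$ is finite, then $H_1\cap H_2$ is finite.*

*Proof.* (a) We have $e(H_1,H_1')\le[H_1'\prec H_1]$. If $H_1\le_vH_2$, then $e(H_2,H_2')\le[H_1\prec H_2']$. If $H_1\le_v\operatorname{Comm}H_2$, then $e(H_2,H_2')\le[H_1\prec\operatorname{Comm}H_2']$ by (2). Apply Lemma 4.2(d) and symmetry.

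(b) This follows from (2) and Lemma 4.2(c).

(c) The meet lies below $[H_1\cap H_2\prec1]$. Apply Lemma 4.2(d), using $[1\prec1]=1$. ∎

We will often use the following observation. Given a nonzero projection $p$, every row and every column contains an entry whose product with $p$ is nonzero. We call such an entry **compatible** with $p$.

## 5. A proof of the main theorem

### 5.1. From subgroups to spheres

**Proposition 5.1.** *If $K\in\mathcal K$ and $e(G_K,H')\ne0$, then $H'\sim G_{K'}$ for some $K'\in\mathcal K'$. Moreover, $\partial K$ is connected if and only if $\partial K'$ is. If they are disconnected and $e(G_K,G_{K'})\,e(T_{b,K},Y')\ne0$, then $Y'\sim T_{b',K'}$ for some $b'\subset\partial K'$.*

*Proof.* Suppose $(E',Z',D')$ is a fork over $H'$. The four corresponding columns commute by Lemma 4.6(b). So for some $E,Z,D$, the product
$$p=e(G_K,H')\,e(E,E')\,e(Z,Z')\,e(D,D')$$
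is a nonzero projection. By Lemma 4.6, the triple $(E,Z,D)$ satisfies conditions 1 and 3 of a fork over $G_K$. If some $Y$ lay strictly between $G_K$ and $E$, an entry $e(Y,Y')$ compatible with $p$ would put $Y'$ strictly between $H'$ and $E'$. So we have a fork over $G_K$, contradicting Proposition 3.7.

By Proposition 3.9 and Lemma 4.6(c), $H'\sim G_{K'}$, where $K'$ is nonempty and its components lie in $\mathcal K'$. Let $K_1'$ be one component, and choose $e(Y,G_{K_1'})$ compatible with $e(G_K,G_{K'})$. By the mirror argument, $Y\sim G_J$ for a nonempty domain $J$ with components in $\mathcal K$. Also $G_J\le_vG_K\le_v\operatorname{Comm}(G_J)$. By Lemma 2.3, $J\subset K$ and $\partial J$ is outside $K$. So $J=K$, and therefore $K'=K_1'$.

Finally, consider the groups in Lemma 3.5(a). Their defining relations pass across the matching by Lemma 4.6. Minimality passes across as well, by the argument used above for condition 2. This proves the remaining claims. ∎

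Call a sphere **big** if its complement has no compact component. Nonseparating spheres are big, and so are the boundary spheres of any $K\in\mathcal K$ with disconnected boundary.

Conversely, let $b$ be a big sided sphere. Take an arc $\alpha$ from $b$ to a disjoint domain $K_0\in\mathcal K$ with connected boundary. Let $N_\alpha$ be the union of $K_0$, a tube around $\alpha$, and a collar on the side that $b$ faces. Then $N_\alpha\in\mathcal K$ has two boundary spheres, one of which is $b$.

For $K\in\mathcal K$ with disconnected boundary and $b\subset\partial K$, define
$$u(b,b')=\sum_{K'\,:\ b'\subset\partial K'}e(G_K,G_{K'})\,e(T_{b,K},T_{b',K'}).\tag{3}$$
As $b'$ ranges over the big sided spheres of $M'$, these are orthogonal projections with sum $1$.

**Lemma 5.2.** *The projection $u(b,b')$ does not depend on $K$, and it equals the mirror projection $u(b',b)$.*

*Proof.* Suppose first that $K\subset L$ share the boundary sphere $b$. By Lemmas 4.6(a) and 3.5(b), the projection defined by $K$ for $b'$ is orthogonal to the one defined by $L$ for any $c'\ne b'$. So the two rows agree.

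For general $K$ and $L$, choose disjoint arcs $\alpha,\beta$ from $b$ to disjoint distant domains with connected boundary. Let $\alpha$ run through $K$ to another boundary sphere and then stay outside $K$, and let $\beta$ do the same for $L$. The first case applies at each step of
$$K\subset K\cup N_\alpha\supset N_\alpha\subset N_\alpha\cup N_\beta\supset N_\beta\subset L\cup N_\beta\supset L.$$

Finally, each summand in (3) lies below $u(b',b)$. So $u(b,b')\le u(b',b)$, and symmetry gives equality. ∎

Thus the rows and columns of $u$ sum to $1$, and $(g,g')\cdot u(b,b')=u(gb,g'b')$. In particular $u(b,b')\in C(\Lambda_b,\Lambda'_{b'})$, where subscripts denote stabilizers.

**Lemma 5.3.** *Let $b,c$ be big sided spheres and let $K\in\mathcal K$.*

*(a) If $e(G_K,G_{K'})\,u(c,c')\ne0$, then $c$ is outside $K$ if and only if $c'$ is outside $K'$. If $c$ is outside $K$, its row commutes with the row of every closed $H\le_vG_K$.*

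*(b) We have $u(\bar b,\overline{b'})=u(b,b')$.*

*(c) Rows of disjoint spheres commute. If $u(b,b')\,u(c,c')\ne0$, then $b,c$ are disjoint if and only if $b',c'$ are.*

*(d) Let $\Sigma$ be a finite system of big spheres, suppose $p=\prod_{b\in\Sigma}u(b,b')\ne0$, and let $\Sigma'$ consist of the spheres $b'$. For each noncompact component $V$ of $M\setminus\Sigma$, there is a component $V'$ of $M'\setminus\Sigma'$ such that a side $b$ faces $V$ if and only if $b'$ faces $V'$.*

*Proof.* (a) If $c$ is outside $K$, then $u(c,c')\in C(G_K,\Lambda'_{c'})$. Lemma 4.2(c) gives the commutation. Lemma 4.2(d) shows that $c'$ is $G_{K'}$-periodic, so it is outside $K'$ by Lemma 2.3(b). The converse is the mirror statement.

(b) The rows of $b$ and $\bar b$ commute by (a) and (3). Suppose $p=u(b,b')\,u(\bar b,c')\ne0$. Using (a) with entries compatible with $p$, we see that $b'$ and $c'$ are outside the same members of $\mathcal K'$. In particular they are disjoint.

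Suppose their underlying spheres differ. Since $c'$ is big, it does not cut off a simply connected piece of $M'\setminus b'$. So some loop in $M'\setminus b'$ crosses it essentially. That loop lies in a member of $\mathcal K'$ missing $b'$, a contradiction. Finally $c'\ne b'$, because the entries of a column are orthogonal. Hence $c'=\overline{b'}$.

(c) Let $b,c$ be disjoint. Since $c$ is big, some side of $b$ faces a noncompact component of $M\setminus(b\cup c)$. By (b), we may assume that it is $b$. Compute (3) using a domain $N_\alpha$ in that component, and apply (a). The converse implication is the mirror statement.

(d) Choose $K_0\subset V$ in $\mathcal K$ with connected boundary, and choose $K_0'$ with $p_0=p\,e(G_{K_0},G_{K_0'})\ne0$. By (a), $p_0$ is a projection and $K_0'$ lies in a component $V'$ of $M'\setminus\Sigma'$.

If $b$ faces $V$, join it to $K_0$ by an arc $\alpha$ in $V$. Compute (3) with $K=N_\alpha$, and take a summand compatible with $p_0$. Its domain $K'$ contains $K_0'$ and has $b'$ in its boundary, and all of $\Sigma'$ is outside $K'$. So $b'$ faces $V'$. Since $\partial K_0'$ is connected, the mirror argument gives the converse. ∎

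By (d), the matrix $u$ matches nonseparating spheres with nonseparating spheres.

### 5.2. Cut systems

A **cut system** is a locally finite system $Y$ of spheres with connected, simply connected complement.

The complement of any locally finite system is exhausted by compact submanifolds bounded by spheres, as one sees by surgering the boundaries of an exhaustion of $M$. So $M\setminus Y$ is the doubled handlebody of a tree, and a sphere in it is determined by its partition of the ends [U, §2]. The set $Y^\pm$ of sides of spheres in $Y$ is a set of isolated ends of $M\setminus Y$. It is dense, because every end of $M$ is accumulated by loops. Hence **a sphere disjoint from $Y$ is determined by its partition of $Y^\pm$**.

The spheres dual to the loops of $\Gamma$ form a cut system. Call a cut system **standard** if it differs from this one in finitely many spheres. A sphere disjoint from a standard system separates only finitely many pairs $\{y,\bar y\}$.

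Countably many commuting rows of $u$ have a joint spectral measure on the space of maps $b\mapsto b'$. The phrase *almost surely* refers to this measure.

**Proposition 5.4.** *Let $Y$ be a standard cut system, and let $\mathcal A_Y$ be the abelian von Neumann algebra generated by its rows. Almost surely, its image $Y'$ is a cut system.*

*If $t$ is a nonseparating sided sphere disjoint from $Y$, then its row lies in $\mathcal A_Y$. Almost surely, $t'$ is disjoint from $Y'$ and partitions $Y'^\pm$ as $t$ partitions $Y^\pm$.*

*Proof. Local finiteness.* Fix $K'\in\mathcal K'$. For each $K\in\mathcal K$, all but finitely many $y\in Y$ are outside $K$. By Lemma 5.3(a), the projection of the event "infinitely many $y'$ are not outside $K'$" is therefore orthogonal to every $e(G_K,G_{K'})$. So it is zero. Thus, almost surely, normal form realizes $Y'$ as a locally finite system. By Lemma 5.3(d), its finite subsystems are nonseparating.

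*Partitions.* Let $t\notin Y$ be nonseparating and disjoint from $Y$. Its row commutes with $\mathcal A_Y$. Let $Y_0\subset Y$ be finite and contain every sphere whose two sides are separated by $t$. Then $M\setminus(Y_0\cup t)$ has two components, and at least one is noncompact. Since $Y_0'$ is nonseparating, Lemma 5.3(d) gives the following, almost surely.

$(*)$ The manifold $M'\setminus(Y_0'\cup t')$ has two components, and the sides facing them correspond to the sides facing the two components of $M\setminus(Y_0\cup t)$.

*Connectedness.* Given $y\in Y$, choose another $y_1\in Y$, and let $t$ enclose exactly the three ends $y,\bar y,y_1$. Apply $(*)$ with $Y_0=\{y,y_1,y_2\}$ for each further $y_2\in Y$. It shows that both sides of $y'$ face one component of $M'\setminus(y'\cup y_1'\cup t')$, and that this component contains no other sphere of $Y'$. So both sides of each $y'$ face the same component of $M'\setminus Y'$. Hence $M'\setminus Y'$ is connected.

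*Simple connectivity.* If this failed, there would be a sphere $z'$ for which the event "$z'$ is a nonseparating sphere of $M'\setminus Y'$" has projection $p\ne0$. Choose $u(z,z')$ compatible with $p$. For each $y\in Y$, there is some $y'$ with $u(z,z')\,u(y,y')\,p\ne0$. By Lemma 5.3(b) and (c), $z$ is disjoint from $y$ and distinct from it. So $u(z,z')$ commutes with $p$, and $(*)$ for $t=z$ fails on the nonzero event $u(z,z')\,p$, a contradiction.

Thus $Y'$ is almost surely a cut system, and $(*)$ gives the statement about partitions. That partition determines $t'$. So $t'$ is a Borel function of $(y')_{y\in Y}$, and the row of $t$ lies in $\mathcal A_Y$. ∎

A **Whitehead move** replaces $y\in Y$ by a sphere that is disjoint from $Y$ and separates $y$ from $\bar y$. It takes standard cut systems to standard cut systems.

Every sphere $t$ becomes disjoint from $Y$ after finitely many such moves. To see this, surger some $y\in Y$ along an innermost disk of $t$. One of the two resulting spheres separates $y$ from $\bar y$, and replacing $y$ by it reduces the number of circles of $t\cap Y$.

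**Corollary 5.5.** *The rows of all nonseparating spheres commute.*

*Proof.* If $Y_1$ is obtained from $Y$ by a Whitehead move, then $\mathcal A_{Y_1}\subset\mathcal A_Y$ by Proposition 5.4. By induction, all these rows lie in $\mathcal A_Y$. ∎

### 5.3. Constructing a diffeomorphism

*Proof of Theorem 1.2.* By Corollary 5.5, the rows of the nonseparating spheres have a joint spectral measure $\Pi$. The columns also sum to $1$, so $\Pi$ is concentrated on bijections $\phi$ between the nonseparating sided spheres of $M$ and those of $M'$. Almost every $\phi$ preserves opposites, preserves disjointness in both directions, and satisfies Proposition 5.4 for each of the countably many standard cut systems. Fix such a $\phi$ and a standard $Y$, and put $Y'=\phi(Y)$.

A clopen set of ends of $M\setminus Y$ is cut out by a nonseparating sphere of $M$ exactly when it separates some pair $\{y,\bar y\}$. Such sets generate the Boolean algebra of clopen sets, since any other clopen set differs from one of them by a point of $Y^\pm$. The same holds in $M'$. The bijection $\phi\colon Y^\pm\to Y'^\pm$ matches the traces of these generators. By density and Stone duality, it extends to a homeomorphism
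$$\operatorname{Ends}(M\setminus Y)\to\operatorname{Ends}(M'\setminus Y').$$

Both manifolds are doubled handlebodies of trees, so this homeomorphism is induced by an orientation-preserving diffeomorphism [ADMQ, U]. Regluing along $Y$ and $Y'$ gives a diffeomorphism $h\colon M\to M'$ that agrees with $\phi$ on $Y^\pm$.

If $t$ is nonseparating and disjoint from $Y$, then $h(t)$ and $\phi(t)$ induce the same partition of $Y'^\pm$, so they are equal. In particular, $h$ and $\phi$ agree on every cut system one Whitehead move from $Y$. By induction, they agree on all nonseparating sided spheres.

The class of $h$ in $\operatorname{Iso}(\Gamma,\Gamma')$ is determined by $\phi$. Indeed, every sphere is disjoint from a standard cut system and is determined by its partition, and the action on spheres is faithful.

So $\operatorname{Iso}(\Gamma,\Gamma')$ maps continuously and injectively into the space of bijections, and its image has full measure. By the Lusin–Souslin theorem, we may regard $\Pi$ as a measure on $\operatorname{Iso}(\Gamma,\Gamma')$. Its equivariance follows from that of $u$. When $\mathcal M=L^\infty(\Omega)$, such a measure is the same as an equivariant measurable map $\Omega\to\operatorname{Iso}(\Gamma,\Gamma')$. ∎

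*Proof of Theorem 1.1 and Corollary 1.3.* Either hypothesis provides a coupling, so $\operatorname{Iso}(\Gamma,\Gamma')$ is nonempty by Theorem 1.2. In particular the end spaces are homeomorphic. Conversely, if they are homeomorphic, then $\Gamma$ and $\Gamma'$ are proper homotopy equivalent [ADMQ], and so $\operatorname{Map}_c(\Gamma)\cong\operatorname{Map}_c(\Gamma')$. ∎

## 6. The remaining cases

Theorem 1.1 compares admissible groups with one another. It does not describe every countable group that is measure equivalent to one of them.

It also leaves out graphs with an end that is not accumulated by loops. For these, a complementary component of a domain can be simply connected, and the proof of Lemma 3.4 does not apply. Some restriction is necessary, since $\operatorname{Map}_c(\Gamma)$ is trivial for every tree.

**Question 6.1.** *Does Theorem 1.2 hold for all locally finite graphs of infinite rank?*
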